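\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Finite surgeries on hyperbolic knots are integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Boyer and Zhang that a nontrivial Dehn surgery on a hyperbolic knot in $S^3$ has finite fundamental group only if its slope is an integer. In particular, a knot has a non-integral finite surgery if and only if it is a torus knot or, up to mirror image, one of six cables of torus knots.
\end{abstract}

\maketitle

\section{Introduction}

A nontrivial Dehn surgery on a knot in $S^3$ is called \emph{finite} if the surgered manifold has finite fundamental group. The finite surgeries on non-hyperbolic knots are known by work of Moser \cite{Moser}, Bleiler and Hodgson \cite{BH}, and Boyer and Zhang \cite{BZ96}. For a hyperbolic knot, the cyclic surgery theorem \cite{CGLS} forces the slope to be an integer when the group is cyclic. Boyer and Zhang \cite{BZ96} proved that in general the slope is integral or half-integral, and they conjectured that the second case never occurs; see also \cite[Problem 1.77]{Kirby}. This is the spherical case of the conjecture that Seifert fibered surgeries on hyperbolic knots are integral.

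The strongest earlier result that we know is due to Li and Ni \cite{LN}. Using $d$-invariants, they showed that a counterexample has one of ten slopes and has the knot Floer homology of a specific torus knot or cable. Knot Floer homology is now known to detect the torus knot in question \cite{FRW}. The eight slopes of Table \ref{table} were left open. Related restrictions on pairs of finite slopes are due to Ni and Zhang \cite{NZ}.

\begin{table}[h]
\centering
\begin{tabular}{c|cccccc}
$(a,b;r)$ & $(11,2;3)$ & $(13,2;3)$ & $(19,2;5)$ & $(21,2;5)$ & $(17,3;3)$ & $(19,3;3)$\\ \hline
$p$ & $43,\ 45$ & $51,\ 53$ & $77$ & $83$ & $103$ & $113$\\
$k=ab$ & $22$ & $26$ & $38$ & $42$ & $51$ & $57$\\
genus $g$ & $7$ & $8$ & $13$ & $14$ & $19$ & $21$
\end{tabular}
\medskip
\caption{The cables with a finite surgery of slope $p/2>0$. The symbol $(a,b;r)$ denotes the $(a,b)$-cable, of winding number $b$, of the torus knot $T(r,2)$.}\label{table}
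\end{table}

Our main result settles the conjecture.

\begin{theorem}\label{main}
Every finite surgery on a hyperbolic knot in $S^3$ has integral slope.
\end{theorem}

Together with the known non-hyperbolic cases, this classifies the non-integral finite surgeries.

\begin{corollary}\label{cor}
\quad
\begin{enumerate}
\item[(i)] A knot in $S^3$ has a non-integral finite surgery if and only if it is a (possibly trivial) torus knot or, up to mirror image, a cable in Table \ref{table}.
\item[(ii)] Each slope $p/2$ in Table \ref{table} is a characterizing slope for the corresponding cable.
\end{enumerate}
\end{corollary}

We next describe the method and its relation to earlier work. We do not show that knot Floer homology detects the six cables. Instead we pass from the slope $p/2=k\pm\frac12$ to the integer slope $k$. On the cable this surgery is a connected sum of two lens spaces. On a hyperbolic counterexample it is an irreducible $L$-space $Y$ with the same torsion, and we show that $Y$ cannot exist.

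The Floer-theoretic step has a parallel in the study of surgeries between lens spaces by Wu and Yang \cite{WY}, which builds on \cite{LMV,NW}. They compare surgery on a homologically essential knot with surgery on a model knot. The difference is measured by integers $V_\xi$, and $V_\xi-V_{\xi+PD[\mu]}$ can only be $0$ or $1$. Applied at one pair of neighboring $\mathrm{Spin}^c$ structures, this dichotomy becomes an arithmetic obstruction. We apply a dichotomy of the same kind at all $\mathrm{Spin}^c$ structures at once, in the formulation by Turaev torsion due to Rasmussen and Rasmussen \cite{RR}. Our homologically essential knots are the cores of Dehn fillings of the two sides of a torus in $Y$.

The proof has three main points. (1) The group $\pi_1(Y)$ has almost no rigid representations in $PSL_2(\C)$, so $Y$ is toroidal. Here we use the Culler--Shalen seminorms of \cite{CGLS,BZ98}, on arbitrary curves of characters and not only on the canonical one. (2) By the gluing theorem of Hanselman, Rasmussen and Watson \cite{HRW}, the torsion of each side of the torus is encoded by a function with values $0$ and $1$. Comparison with the cable shows that many Fourier coefficients of these functions vanish. (3) Since $k$ is large compared with the genus, the intersection graph methods of Gordon and Luecke \cite{GL} produce a Seifert piece in $Y$. Such a piece turns out to be incompatible with (1) and (2).

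Section \ref{prelim} fixes notation and computes the torsion of $Y$. Sections \ref{rigid}, \ref{formula} and \ref{tori} treat the three points in order. Section \ref{seifert} rules out the Seifert piece and proves Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminaries}\label{prelim}

\subsection{The candidate surgeries}
We use the geometrization theorem throughout. Our starting point is the following result.

\begin{theorem}[Boyer--Zhang \cite{BZ96}, Li--Ni \cite{LN}]\label{LiNi}
Suppose that a hyperbolic knot $K\subset S^3$ has a non-integral finite surgery of positive slope. Then the slope is $p/2$ with $p$ odd, and $\widehat{HFK}(K)\cong\widehat{HFK}(K_0)$ for a non-hyperbolic knot $K_0$ whose $p/2$-surgery has finite non-cyclic fundamental group. Explicitly, $K_0$ is $T(3,2)$ or $T(5,2)$, or $K_0$ and $p$ appear in a column of Table \ref{table}.
\end{theorem}

Knot Floer homology detects $T(3,2)$ and $T(5,2)$ \cite{Gh,FRW}, so these two cases do not occur. \emph{Until the proof of Theorem \ref{main}, we suppose that $K$ is a hyperbolic knot as in Theorem \ref{LiNi}, belonging to a column of Table \ref{table}.}

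Let $M$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$. Put
\[\alpha=p\mu+2\lambda,\qquad \beta=k\mu+\lambda,\qquad Y=M(\beta).\]
Then $\alpha=2\beta\pm\mu$, and $H_1(Y)=\Z/k$ is generated by $\mu$. The knot $K$ has genus $g$ and Alexander polynomial
\begin{equation}\label{alex}
\Delta_K(z)=\Delta_{a,b}(z)\,\Delta_{r,2}(z^b),\qquad\text{where}\quad \Delta_{m,n}(z)=\frac{(z^{mn}-1)(z-1)}{(z^m-1)(z^n-1)}.
\end{equation}
In each column $k$ is square-free, $a=2br\pm1$, and
\begin{equation}\label{ineq}
4(k-2g)>k.
\end{equation}
The numbers $a$ and $b$ are prime, except for $a=21$. We write $\ell\geq7$ for the largest prime factor of $k$. Since $M(\alpha)$ is an $L$-space and $k\geq 2g-1$, the manifold $Y$ is an $L$-space \cite{OSlens,OSrat}.

\subsection{Torsion}
We refer to Turaev \cite{Tur} for the following facts. Let $X$ be a compact oriented $3$-manifold whose boundary is empty or a torus, and let $\chi\colon H_1(X)\to S^1$ be a nontrivial character. Let $\tau(X,\chi)\geq0$ be the absolute value of the Reidemeister torsion, which is zero exactly when $H^1(X;\chi)\neq0$. It is multiplicative under gluing along a torus on which $\chi$ is nontrivial. When $\chi$ is understood, we write
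\[[\xi]=|1-\chi(\xi)|\qquad\text{for }\xi\in H_1(X).\]
A solid torus with core $\xi$ has torsion $1/[\xi]$. Suppose that $X$ is obtained by attaching a $2$-handle to a genus two handlebody along a word $c$ in free generators $x,y$. Then $\tau(X,\chi)=|\chi(\partial c/\partial x)|/[y]$ if $\chi(y)\ne1$, and $\tau(X,\chi)=0$ exactly when $\chi$ kills both Fox derivatives of $c$.

\begin{lemma}\label{torY}
Let $\chi$ be a nontrivial character of $H_1(Y)$.
\begin{enumerate}
\item[(i)] If the order of $\chi$ divides neither $a$ nor $b$, then $\tau(Y,\chi)=0$.
\item[(ii)] If the order of $\chi$ divides $a$, then $\tau(Y,\chi)=b/([2b\mu][rb\mu])$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\tau(Y,\chi)=|\Delta_K(\chi(\mu))|/[\mu]^2$. In case (i), the first factor in \eqref{alex} vanishes. In case (ii), the two factors have absolute values $b[\mu]/[b\mu]$ and $[2br\mu][b\mu]/([2b\mu][rb\mu])$, and $[2br\mu]=[\mu]$.
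\end{proof}

\subsection{Roots of unity}
For a subset $A\subset\Z/k$, put $\chi(A)=\sum_{s\in A}\chi(s)$. By Galois conjugation, the vanishing of $\chi(A)$ depends only on the order of $\chi$.

\begin{lemma}\label{sums}
Let $A$ be a subset of $\Z/k$.
\begin{enumerate}
\item[(i)] If $k\neq42$ and $\chi(A)=0$ for $\chi$ of order $k$, then $A$ is invariant under a subgroup of prime order.
\item[(ii)] Suppose that $k=42$, that $\chi(A)=0$ for $\chi$ of orders $14$ and $42$, and that $A+21\neq A$. Then there is a coset $C$ of the subgroup of order $7$ with $C\subset A$ and $(C+21)\cap A=\emptyset$. If also $\chi(A)=0$ for $\chi$ of order $6$, then $A$ is a coset of the subgroup of order $21$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), Fourier inversion writes the indicator function $1_A$ on $\Z/a\times\Z/b$ as $f(i)+f'(j)$. It takes at most two values, so $f$ or $f'$ is constant.

In (ii), the nonzero function $1_A(s)-1_A(s+21)$ is a combination of characters of orders $2$ and $6$. It is therefore invariant under the subgroup of order $7$, and we take for $C$ a coset on which it equals $1$. Under the last hypothesis, the function is a multiple of the character of order $2$.
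\end{proof}

\begin{lemma}[Franz; see \cite{Tur1}]\label{Franz}
Let $\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n$ be generators of a finite cyclic group. If $\prod[\xi_i]=\prod[\eta_i]$ for every nontrivial character, then $\xi_i=\pm\eta_i$ after reordering.
\end{lemma}

\section{Rigid representations and atoroidal surgeries}\label{rigid}

\subsection{A bound on rigid representations}
Call a representation $\pi_1(Y)\to PSL_2(\C)$ \emph{rigid} if it is irreducible, its image has no parabolic element, and every nearby representation is conjugate to it.

\begin{prop}\label{budget}
There do not exist two non-conjugate rigid representations $\rho,\rho'$ of $\pi_1(Y)$ such that the image of $\rho$ has no abelian subgroup of index two.
\end{prop}

Let $X(M)$ be the variety of $SL_2(\C)$-characters of $\pi_1(M)$. For $\gamma\in H_1(\partial M)$, put $f_\gamma=(\operatorname{tr}\gamma)^2-4$. Let $C\subset X(M)$ be an irreducible curve containing an irreducible character, and let $\widetilde C$ be its smooth projective model. The degree $\|\gamma\|_C$ of $f_\gamma$ on $\widetilde C$ is a seminorm in $\gamma$. Write $Z_y$ for the order of zero at $y\in\widetilde C$. The next result is \cite[Propositions 1.5.2 and 1.6.1]{CGLS} for the canonical curve; arbitrary curves are treated in \cite[Section 4]{BZ98}.

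\begin{theorem}\label{CS}
Let $\gamma$ be a slope that is not a boundary slope, and let $\delta\in H_1(\partial M)$. Suppose that $f_\gamma$ and $f_\delta$ are nonconstant on $C$ and that $Z_y(f_\gamma)>Z_y(f_\delta)$. If $y$ is an ideal point, then $M(\gamma)$ contains a closed incompressible surface of positive genus. Otherwise, $y$ lies over the character of a representation that sends $\gamma$ to $\pm I$ and has non-cyclic image in $PSL_2(\C)$.
\end{theorem}

If $\gamma$ is a boundary slope, then by \cite[Theorem 2.0.3]{CGLS} either $M(\gamma)$ is Haken or reducible, or some closed essential surface in $M$ stays incompressible in every filling at distance greater than one from $\gamma$. The slopes $\mu$ and $\alpha$ are at distance two, and both fillings have finite fundamental group. Hence neither is a boundary slope.

Let $\mathcal A\subset X(M)$ be the set of characters of irreducible representations that send $\alpha$ to $\pm I$. The following lemma is essentially in \cite{BZ96}.

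\begin{lemma}\label{smooth}
The set $\mathcal A$ has at most four points. Each lies on at most one curve in $X(M)$. It is a smooth point of that curve, at which $f_\alpha$ vanishes to order exactly two.
\end{lemma}

\begin{proof}
Let $\rho$ represent a point of $\mathcal A$. Its image in $PSL_2(\C)$ is finite, is not cyclic, and has abelianization of odd order, so it is $A_4$ or $A_5$. These groups have trivial center, so the projective representation factors through the base orbifold group of $M(\alpha)$. That group is also $A_4$ or $A_5$, and has at most two irreducible representations in $PSL_2(\C)$ up to conjugacy. Each has two lifts to $SL_2(\C)$ over $\pi_1(M)$. Thus $|\mathcal A|\leq4$.

Since $\mu$ normally generates $\pi_1(M)$, the finite order element $\rho(\mu)$ is not central. Near the character of $\rho$, we can therefore write the eigenvalues of $\alpha$ as $\pm e^{w},\pm e^{-w}$, where $w$ is holomorphic and vanishes at $\rho$. The Zariski tangent space of $X(M)$ embeds in $H^1(M;\operatorname{Ad}\rho)$. Every class in this group has a representative cocycle that is diagonal on $\pi_1(\partial M)$. If $dw$ vanishes on the class, then this cocycle vanishes on $\alpha$. It then descends to the finite group $\pi_1(M(\alpha))$, so it is a coboundary. Hence $w$ embeds a neighborhood of the character in $\C$. Finally, $f_\alpha=4\sinh^2w$.
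\end{proof}

\begin{proof}[Proof of Proposition \ref{budget}]
Suppose that $\rho$ and $\rho'$ exist. Each has two lifts $\pi_1(M)\to SL_2(\C)$. The lifts of $\rho$ are not conjugate, since a conjugating matrix would be non-central and would commute with the image of the subgroup of index two. So the lifts give a set $\mathcal R\subset X(M)$ of at least three characters.

Let $x\in\mathcal R$. The image of $\mu$ is neither central nor parabolic, and $\beta$ maps to $\pm I$. Therefore
\[f_\beta(x)=0,\qquad f_\alpha(x)=f_\mu(x)\neq0.\]
By Thurston's dimension estimate \cite[Proposition 3.2.1]{CS}, an irreducible character that is non-central on $\partial M$ lies on a curve in $X(M)$. Choose such a curve through each $x$. Near $x$ the peripheral subgroup is diagonalizable. So $f_\beta$ is locally the square of a holomorphic function, and it vanishes only where $\beta$ maps to $\pm I$. By rigidity, $x$ is an isolated zero of $f_\beta$. Its order is at least two.

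Let $C$ be one of the chosen curves, and put $n_C=|\mathcal R\cap C|$ and $m_C=|\mathcal A\cap C|$. We compare the zeros of $f_\mu$ and $f_\alpha$ with those of $f_\beta$. A finite reducible subgroup of $PSL_2(\C)$ is cyclic, so Theorem \ref{CS} and Lemma \ref{smooth} give
\[\|\mu\|_C\leq\|\beta\|_C-2n_C,\qquad \|\alpha\|_C\leq\|\beta\|_C-2n_C+2m_C.\]
These inequalities also hold if $f_\mu$ or $f_\alpha$ is constant, because $\|\beta\|_C\geq2n_C$. On the other hand, $2\|\beta\|_C\leq\|\alpha\|_C+\|\mu\|_C$. Hence $2n_C\leq m_C$. Summing over the distinct chosen curves gives $6\leq|\mathcal A|\leq4$, a contradiction.
\end{proof}

\subsection{Atoroidal surgeries}
Let $\Gamma(d_1,d_2,d_3)$ be the orientation-preserving triangle group, where $d_i\geq2$. If it is not Euclidean, then it acts on $S^2$ or $\mathbb H^2$, and so embeds in $PSL_2(\C)$. We call the Galois conjugates of this embedding \emph{standard}. They are faithful and irreducible, and their images have no parabolic elements. They are also locally rigid, since the traces of the three generators are locally constant and determine the character.

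Call the triple \emph{large} if at most one $d_i$ equals $2$ and some $d_i$ is not in $\{2,3,4,6\}$. In this case the group is not Euclidean and has no abelian subgroup of index two. It has two non-conjugate standard representations, because $\cos(2\pi/d_i)$ is irrational for some $i$.

\begin{prop}\label{toroidal}
The manifold $Y$ is irreducible and contains an incompressible torus.
\end{prop}

\begin{proof}
A reducing slope of a non-cable knot has absolute value at most $2g-1$ \cite{MS}, so $Y$ is irreducible. Suppose that it contains no incompressible torus. There are two cases.

\medskip\noindent
Case i: $Y$ is hyperbolic. The holonomy representation and its complex conjugate are rigid, and they are not conjugate in $PSL_2(\C)$. This contradicts Proposition \ref{budget}.

\medskip\noindent
Case ii: $Y$ is Seifert fibered over $S^2$ with at most three singular fibers. A character $\chi$ of order $k$ has $H^1(Y;\chi)\neq0$ by Lemma \ref{torY}. So $\pi_1(Y)$ is infinite, and $\chi$ kills the regular fiber, which is central. Thus the base orbifold group is a triangle group with abelianization $\Z/k$. The prime $\ell$ divides two of its orders, so the triple is large.

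The standard representations pull back to rigid representations of $\pi_1(Y)$. Indeed, the centralizer of an irreducible subgroup of $PSL_2(\C)$ has exponent at most two, so nearby representations still kill the fiber. This again contradicts Proposition \ref{budget}.
\end{proof}

\section{A torsion formula for homologically essential knots}\label{formula}

\subsection{Homological analysis}
A torus $T\subset Y$ splits $Y$ into rational homology solid tori $N_1$ and $N_2$. Let $G_i$ be the torsion subgroup of $H_1(N_i)$, and put $t_i=|G_i|$. Let $\lambda_i\in H_1(T)$ be the rational longitude of $N_i$, let $o_i$ be its order in $G_i$, and put $D=|\lambda_1\cdot\lambda_2|$. The Mayer--Vietoris sequence gives the standard formula
\[k=o_1o_2t_1t_2D.\]
Since $o_i$ divides $t_i$ and $k$ is square-free, $o_1=o_2=1$. In particular, $Y$ does not contain the twisted $I$-bundle over the Klein bottle, whose rational longitude has order two.

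Choose $\mu_i\in H_1(T)$ with $|\mu_i\cdot\lambda_i|=1$. Then $H_1(N_i)=\Z\mu_i\oplus G_i$, and a class $\gamma\in H_1(T)$ maps to $m_i(\gamma)\mu_i$, where $|m_i(\gamma)|=|\gamma\cdot\lambda_i|$. The map $(m_1,m_2)$ identifies $H_1(T)$ with a lattice
\begin{equation}\label{lattice}
\{(m_1,m_2)\in\Z^2 : m_2\equiv vm_1 \pmod D\},
\end{equation}
where $v$ is a unit modulo $D$. Let $u$ be its inverse, and take $0\leq u,v<D$. Then
\[H_1(Y)=\langle\mu_1\rangle\oplus G_1\oplus G_2,\qquad \langle\mu_1\rangle\cong\Z/D,\qquad \mu_2=u\mu_1.\]
The numbers $D,t_1,t_2$ are pairwise coprime. If $\chi(\mu_1)\neq1$, then
\begin{equation}\label{mult}
\tau(Y,\chi)=\tau(N_1,\chi)\,\tau(N_2,\chi).
\end{equation}

\subsection{The $L$-space condition}
From now on, $T$ is incompressible. The Turaev torsion $\tau(N_i)$ is a Laurent series in $\mu_i$ with coefficients in $\Z[G_i]$. It represents a rational function whose value at $\chi$ has absolute value $\tau(N_i,\chi)$. We state two known results in the form that applies here.

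\begin{theorem}[Hanselman--Rasmussen--Watson \cite{HRW}]\label{gluing}
Every slope on $T$ is in the interior of the set of $L$-space slopes of $N_1$ or of $N_2$. In particular, each $N_i$ has more than one $L$-space slope.
\end{theorem}

\begin{theorem}[Rasmussen--Rasmussen \cite{RR}]\label{RRthm}
For $i=1,2$ we have $\tau(N_i)=\sum_{s\in S^i}s$ for a subset $S^i\subset\Z\mu_i\oplus G_i$. The $\mu_i$-coordinate is bounded below on $S^i$, and $S^i$ contains every element for which it is sufficiently large. Let
\[E_i=\{m\geq0 : S^i+m\mu_i\subset S^i\}.\]
If $\gamma$ is an interior $L$-space slope of $N_i$, then $|m_i(\gamma)|\in E_i$. Moreover, $1\notin E_i$.
\end{theorem}

The statement about $\gamma$ follows from the description of $L$-space intervals in \cite[Theorem 1.6]{RR}. If $1\in E_i$, then $N_i$ is a generalized solid torus and has a planar Seifert surface \cite[Section 7]{RR}. As $o_i=1$, that surface would be a compressing disk for $T$. Note that each $E_i$ is closed under addition.

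\begin{prop}\label{periods}
\quad
\begin{enumerate}
\item[(i)] If $m_1,m_2\geq0$ and $m_2\equiv\pm vm_1\pmod D$, then $m_1\in E_1$ or $m_2\in E_2$.
\item[(ii)] We have $2\leq u,v\leq D-2$. Moreover, $u,D-u\in E_1$ and $v,D-v\in E_2$.
\item[(iii)] The prime $\ell$ divides $D$, and $t_1t_2$ divides $6$.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), one of $(m_1,\pm m_2)$ lies in \eqref{lattice} and is a multiple of a primitive class. Apply Theorems \ref{gluing} and \ref{RRthm} to that class. Taking $m_1=1$ or $m_2=1$ gives (ii). In particular there is a unit other than $\pm1$ modulo $D$, so $D$ does not divide $6$. Since $k/\ell$ divides $6$, we obtain (iii).
\end{proof}

For $h\in G_1$, let $S_h=\{j\in\Z: j\mu_1+h\in S^1\}$. The Alexander polynomial of $N_1$ is
\[\Delta_1(z)=(1-z)\sum_{h\in G_1}\sum_{j\in S_h}z^j,\qquad \Delta_1(1)=t_1.\]
We define $\Delta_2$ in the same way.

\begin{prop}\label{twovalued}
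There is a subset $B$ of $\langle\mu_1\rangle\oplus G_1\subset H_1(Y)$ with the following properties.
\begin{enumerate}
\item[(i)] For each $h\in G_1$, the coset $\langle\mu_1\rangle+h$ contains exactly $u$ elements of $B$. Hence $B$ is not invariant under any nontrivial subgroup of $\langle\mu_1\rangle$.
\item[(ii)] If $\chi(\mu_1)\neq1$, then $|\chi(B)|=[\mu_2]\,\tau(N_1,\chi)$.
\item[(iii)] If $B+h_0=B$ for some $h_0\in G_1$, then $S_{h+h_0}=S_h$ for all $h$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $D=u+(D-u)\in E_1$, the set $S_h$ is determined by the function
\[w_h(i)=\min\{j\in S_h: j\equiv i \pmod D\},\qquad i\in\Z/D.\]
In the image of $(1-\mu_1^u)\tau(N_1)$ in $\Z[H_1(Y)]$, the coefficient of $i\mu_1+h$ is
\[B_h(i)=\frac{w_h(i-u)+u-w_h(i)}{D}.\]
It is at least $0$ because $u\in E_1$, and at most $1$ because $D-u\in E_1$. So these coefficients form the indicator function of a set $B$, which satisfies (ii). Summing over $i$ gives $u$. As $\gcd(u,D)=1$, this proves (i).

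The function $B_h$ determines $w_h$ up to a constant. So in (iii), $S_{h+h_0}$ is a translate of $S_h$. For a fixed large integer $R$, let $c_h$ be the number of elements of $S_h$ below $R$. It suffices to show that $c_h$ does not depend on $h$. Let $\psi$ be a nontrivial character of $H_1(N_1)$ with $\psi(\mu_1)=1$. It is trivial on $T$, so by duality $N_1$ is not $\psi$-acyclic. Thus $0=\tau(N_1,\psi)=|\sum_h\psi(h)c_h|$ for every such $\psi$, as required.
\end{proof}

\begin{remark}
The core of the $L$-space $N_1(\lambda_2)$ is a homologically essential knot in the class $\mu_2$. Up to a constant and a sign, the indicator function of $B$ is half the second difference of the $d$-invariants along this class. In this form it resembles the dichotomy of \cite{WY}. The interpretation by $d$-invariants is not needed below.
\end{remark}

\section{Toroidal surgeries}\label{tori}

Write $D^2(n_1,n_2)$ for a Seifert fiber space over the disk with two singular fibers, of orders $n_1,n_2\geq2$. This section proves the following.

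\begin{prop}\label{leaf}
Some incompressible torus in $Y$ bounds a Seifert fiber space $D^2(n_1,n_2)$.
\end{prop}

\subsection{Scharlemann cycles}
We use the standard setup of \cite{CGLS,GL}. Let $K^*\subset Y$ be the dual knot. Among all incompressible tori in $Y$, choose $T$ so that $\nu=|T\cap K^*|$ is minimal. The number $\nu$ is even, and it is positive because $M$ is hyperbolic. The surface $P=T\cap M$ is essential in $M$. Label the components of $\partial P$ by $1,\dots,\nu$ in order along $\partial M$. The disks that they bound in $T$ are the \emph{vertices}.

Let $F$ be a Seifert surface of genus $g$. We arrange that $\partial F$ meets each component of $\partial P$ in $k$ points, and that all arcs and circles of $F\cap P$ are essential in both surfaces. The $k\nu/2$ arcs are the \emph{edges}. By the parity rule, the two ends of an edge have different labels.

Cutting $F$ along $F\cap P$ gives the \emph{faces}. An arc of $\partial F$ from label $j$ to label $j+1$ is a \emph{corner of type $j$}, where $1\leq j\leq\nu$. A \emph{Scharlemann cycle} is a disk face whose corners all have the same type $j$. Its \emph{length} is its number of corners, which is at least two. Its edges join the vertices $j$ and $j+1$.

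The next lemma is a counting version of an argument of Hayashi and Motegi \cite{HM}.

\begin{lemma}\label{count}
There are at least $k-2g+1$ Scharlemann cycles.
\end{lemma}

\begin{proof}
Follow the oriented boundary of a face. When we traverse an edge from label $j$ to label $i$, the type of the corner changes from $j-1$ to $i$, where type $0$ means type $\nu$. Call this side of the edge \emph{rising} if the type strictly increases. The $k$ edges with an end labeled $1$ have no rising side. Every other edge has exactly one.

The Euler characteristics of the faces add up to $1-2g+k\nu/2$. Subtract from each the number of rising sides of that face. The total becomes $k-2g+1$. A face contributes positively only if it is a disk without rising sides, and then it contributes $1$. Around such a disk the type is constant.
\end{proof}

Let $f$ be a Scharlemann cycle of length $n$, and let $N$ be the side of $T$ that contains it. Let $h\subset N$ be the part of the filling solid torus between its two vertices. The edges and vertices of $f$ do not lie in a disk in $T$, since otherwise $Y$ would have a nontrivial lens space summand.

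Number the corners of $f$ in cyclic order around $h$. Following $\partial f$ from each corner to the next defines an $n$-cycle $\sigma$. The edges and vertices of $f$ have a planar neighborhood in $T$ exactly when $\sigma$ preserves the cyclic order, that is, when $\sigma$ is a rotation. In that case they lie in an essential annulus $A\subset T$, in which the edges form two families of parallel arcs.

Suppose now that $\nu=2$. Then $H=N\cap M$ is a genus two handlebody. Indeed, cutting $H$ along $f$ leaves a submanifold $V\subset S^3$ bounded by a torus. If $V$ were not a solid torus, then $\partial V$ would be incompressible in $M$, and hence parallel to $\partial M$. This is impossible, since the essential surface $P$ would lie between these two tori. Let $y$ generate $\pi_1(V)$, and let $x$ be dual to $f$. The manifold $N$ is obtained from $H$ by attaching the $2$-handle $h$ along a curve $c$ that crosses $\partial f$ coherently $n$ times. Thus
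\begin{equation}\label{word}
c=xy^{e_1}xy^{e_2}\cdots xy^{e_n}.
\end{equation}
This word is not a proper power, since $\pi_1(N)$ is torsion-free.

\begin{lemma}\label{short}
The conclusion of Proposition \ref{leaf} holds in each of the following cases:
\begin{enumerate}
\item[(i)] two Scharlemann cycles have no vertex in common;
\item[(ii)] some Scharlemann cycle has length at most three;
\item[(iii)] $\nu=2$, and some Scharlemann cycle has length four.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that the edges of $f$ lie in an essential annulus $A$. Let $W$ be a regular neighborhood of $A\cup h\cup f$ in $N$. Its boundary is a torus $A\cup A'$. The torus $(T-A)\cup A'$ meets $K^*$ in $\nu-2$ points, so it is compressible in $Y$. It contains an essential curve of $T$, so it does not lie in a ball. It therefore bounds a solid torus, which must be the closure of $N-W$. If $W$ is also a solid torus, then $N$ is a union of two solid tori along an essential annulus, and $N=D^2(n_1,n_2)$.

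In case (i), the two cycles lie in disjoint essential annuli. One of these annuli contains at most $\nu/2$ vertices. The corresponding torus $\partial W$ meets $K^*$ in at most $\nu-2$ points, so the same argument shows that $W$ is a solid torus.

In case (ii), $\sigma$ is a rotation, and one family in $A$ consists of a single edge. Then $\partial f$ crosses a meridian disk of the handlebody $(A\times I)\cup h$ exactly once. Hence $W$ is a solid torus.

In case (iii), suppose that $\sigma$ is a rotation. It is then a rotation by $\pm1$. If one family is a single edge, we argue as in (ii). Otherwise $\pi_1(W)=\langle q_1,q_2\mid q_1^2q_2^2\rangle$, so $W$ is the twisted $I$-bundle over the Klein bottle. This was excluded in Section \ref{formula}.

It remains to treat case (iii) when $\sigma$ is not a rotation. After a cyclic renumbering, $\sigma=(1\,2\,4\,3)$. The edges and vertices of $f$ now cut $T$ into disks. The edges from corner $2$ to corner $4$ and from corner $3$ to corner $1$ are adjacent at both ends. So in $\partial H$ cut along $\partial f$, the arcs of $c$ from $2$ to $3$ and from $4$ to $1$ cobound a rectangle. A neighborhood of $f$ and this rectangle is a solid torus $V'$, cut off from $H$ by a disk $E$.

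The curve $c$ meets the punctured torus $\partial V'-E$ in two arcs, each of which crosses $\partial f$ twice coherently. Disjoint essential arcs in a punctured torus are either parallel or form a basis of relative homology. Since both intersection numbers are even, our arcs are parallel. Hence $E$ and the two arcs lie in an annulus $A''\subset\partial V'$ that winds twice around $V'$.

Push $A''$ slightly into $V'$ and cut along it. This gives $N=N'\cup_{A''}V'$, where $N'$ is obtained from a genus two handlebody by attaching a $2$-handle along a word $x'y^{i}x'y^{j}$. Thus $\pi_1(N')=\langle q,y\mid q^2=y^{i-j}\rangle$. Since $Y$ is irreducible, $N'$ is irreducible and $A''$ is essential in $\partial N'$. If $N'$ is a solid torus, then $N=D^2(2,n_2)$. Otherwise $N'=D^2(2,|i-j|)$. In that case $N$ is the union of $N'$ and a cable space, so $\partial N'$ is incompressible in $Y$.
\end{proof}

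\subsection{The existence of a Seifert piece}

\begin{proof}[Proof of Proposition \ref{leaf}]
Suppose that no case of Lemma \ref{short} occurs. If $\nu\geq4$, then all Scharlemann cycles have a common vertex, and no two share an edge. Their total length is then at most $k$. By Lemma \ref{count} and \eqref{ineq}, one of them has length at most three, a contradiction. Hence $\nu=2$, and every Scharlemann cycle has length at least five. On each side of $T$ there are exactly $k$ corners.

For a Scharlemann cycle $f$ on the side $N$, consider the word \eqref{word}. Let $\deg\colon\pi_1(H)\to\Z$ be the intersection number with $F$, and put $s_j=\deg(xy^{e_1}\cdots xy^{e_j})$. The curve $c$ crosses $F$ coherently $k$ times, and $f\subset F$. With suitable orientations, it follows that
\[0=s_0<s_1<\dots<s_n=k.\]
So $\partial c/\partial x$ maps to the sum of the elements of the $n$-element set $\Sigma_f=\{s_0,\dots,s_{n-1}\}\subset\Z/k$. We record three facts.
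\begin{enumerate}
\item[(a)] If $\tau(N,\chi)=0$, then $\chi(\Sigma_f)=0$ and $\chi(\partial c/\partial y)=0$.
\item[(b)] If $\Sigma_f$ is invariant under a nontrivial translation, then $\deg y=0$ and $\deg x=k/n$. Indeed, $s_j-s_{j-1}=\deg x+e_j\deg y$, so otherwise $c$ would be a proper power.
\item[(c)] The set $\Sigma_f$ is invariant under a reflection $s\mapsto s^*-s$. This follows from $\partial c/\partial x\doteq(1-y)\tau(N)$ and the symmetry of torsion.
\end{enumerate}
By Proposition \ref{periods}(iii), formula \eqref{mult} applies to every character whose order is divisible by $\ell$.

\medskip\noindent
Case i: $k\neq42$. Let $\chi$ have order $k$. By Lemma \ref{torY}, $\tau(N,\chi)=0$ for one side $N$. Let $f$ be a Scharlemann cycle on that side. By (a), (b) and Lemma \ref{sums}(i), $\chi(y)=1$ and $\chi(x)$ is a primitive $n$-th root of unity, where $n$ divides $k$. Then (a) gives $\sum_je_j\chi(x)^j=0$. If $n$ were prime, all the $e_j$ would be equal, and $c$ would be a proper power. So $n=k$.

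Thus $N$ contains at most one Scharlemann cycle, and the other side contains at least $k-2g$. This gives $5(k-2g)\leq k$, contrary to \eqref{ineq}.

\medskip\noindent
Case ii: $k=42$. There are at least $15$ Scharlemann cycles, and at most $8$ on each side. So one side, say $N_2$, contains eight, and among them a cycle $f_2$ of length five. The side $N_1$ contains at least seven, and among them a cycle $f_1$ of length five or six.

A vanishing sum of five roots of unity is either a rotated sum of the fifth roots of unity, or a rotated sum of the square roots plus a rotated sum of the cube roots \cite[Section 3]{PR}. So $\chi(\Sigma_{f_2})\neq0$ for $\chi$ of order $14$. Suppose that $\chi(\Sigma_{f_2})=0$ for $\chi$ of order $42$. Then $\Sigma_{f_2}$ is the disjoint union of two cosets $s+\langle21\rangle$ and $s'+\langle14\rangle$. The reflection in (c) preserves each coset, so $2s\equiv s^*\equiv2s'\pmod7$. But then the cosets meet, a contradiction.

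By (a), Lemma \ref{torY} and \eqref{mult}, we have $\tau(N_1,\chi)=0$ for $\chi$ of orders $14$ and $42$. Since $|\Sigma_{f_1}|<7$, Lemma \ref{sums}(ii) gives $\Sigma_{f_1}+21=\Sigma_{f_1}$. By (b), the image of $H_1(N_1)$ in $H_1(Y)$ has order $6$. This contradicts $7\mid D$.
\end{proof}

\section{Surgeries with a Seifert piece}\label{seifert}

By Proposition \ref{leaf}, we may choose the torus $T$ of Section \ref{formula} so that $N_2=D^2(n_1,n_2)$. Let $x_1,x_2$ be the singular fibers, and let $\phi$ be the regular fiber. Then $\pi_1(N_2)=\langle x_1,x_2\mid x_1^{n_1}=x_2^{n_2}\rangle$, with $\phi=x_1^{n_1}$. We have $t_2=\gcd(n_1,n_2)$, and $(n_1,n_2)\neq(2,2)$ since $Y$ contains no Klein bottle. Fox calculus gives
\begin{equation}\label{torS}
\tau(N_2,\chi)=
\begin{cases}
[\phi]/([x_1][x_2]) & \text{if }\chi(x_1)\neq1\text{ and }\chi(x_2)\neq1,\\
n_j/[x_i] & \text{if }\chi(x_i)\neq1\text{ and }\chi(x_j)=1.
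\end{cases}
\end{equation}
In particular, $\tau(N_2,\chi)=0$ only if $\chi(\phi)=1$.

If $t_2=1$, then we can orient the fibers so that $x_1=n_2\mu_2$, $x_2=n_1\mu_2$ and $\phi=n_1n_2\mu_2$ in homology. In this case $E_2$ is the semigroup $\langle n_1,n_2\rangle$. We will use the elementary fact that
\begin{equation}\label{semi}
\text{if $i+j=n_1n_2$ with $i,j\in\langle n_1,n_2\rangle$, then $n_1$ or $n_2$ divides $i$.}
\end{equation}

Put $e=|\phi\cdot\lambda_1|$, so that $\phi=\pm e\mu_1$ in $H_1(Y)$. The filling $N_2(\lambda_1)$ has cyclic first homology of order $Dt_2$. If $e=0$, this filling is a connected sum of two lens spaces, so $t_2=1$ and $D=n_1n_2$. Then \eqref{semi}, applied to $v$ and $D-v$, contradicts $\gcd(v,D)=1$. Hence $e\geq1$.

\subsection{Representations from the Seifert piece}
The homomorphism $\pi_1(N_1)\to\Z\mu_1$ induces a surjection $\pi_1(Y)\to\pi_1(N_2(\lambda_1))$. If $e\geq2$, then killing $\phi$ gives a further surjection onto $\Gamma(n_1,n_2,e)$. It sends $\mu_1$ to a generator of the third cyclic subgroup. The proof below adapts a deformation argument of Klassen \cite{Kl}.

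\begin{lemma}\label{pull}
Let $d_1\mid n_1$, $d_2\mid n_2$ and $d\mid e$, where $d_1,d_2,d\geq2$ and the triple is not Euclidean. If $\Delta_1$ does not vanish at the primitive $d$-th roots of unity, then the standard representations of $\Gamma(d_1,d_2,d)$ pull back to rigid representations of $\pi_1(Y)$. In this case the triple is not large.
\end{lemma}

\begin{proof}
Let $\rho$ be such a pullback. On $\pi_1(N_1)$, the module $\operatorname{Ad}\rho$ splits as $\C\oplus\C_z\oplus\C_{z^{-1}}$, where $z$ is a primitive $d$-th root of unity. By hypothesis $H^1(N_1;\C_{z^{\pm1}})=0$, so the space of cocycles has dimension three. The representations of $\pi_1(N_1)$ that factor through $\Z\mu_1$ form a smooth variety of dimension three. They therefore fill a neighborhood of $\rho|_{\pi_1(N_1)}$.

So every representation of $\pi_1(Y)$ near $\rho$ factors through $\pi_1(N_2(\lambda_1))$. It kills $\phi$, as in Proposition \ref{toroidal}. The traces of the three generators of $\Gamma(n_1,n_2,e)$ are locally constant, so it is conjugate to $\rho$. The last statement follows from Proposition \ref{budget}.
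\end{proof}

If an integer polynomial vanishes at a nontrivial root of unity whose order is a power of a prime $q$, then $q$ divides its value at $1$. Now $\Delta_1(1)$ divides $6$, and $(n_1,n_2,q)$ is large for every prime $q\geq5$. Hence Lemma \ref{pull} shows that
\begin{equation}\label{e23}
\text{$e$ has no prime factor other than $2$ and $3$.}
\end{equation}

\subsection{The torsion of the other side}

\begin{prop}\label{structure}
The number $b$ divides $t_1$, and $S_{h+h_0}=S_h$ whenever $h_0\in G_1$ has order $b$. Consequently $\Delta_1=bQ$, where $Q\in\Z[z^{\pm1}]$ and $Q(1)=t_1/b$. Moreover, either $(D,t_1,t_2)=(a,b,1)$, or $k=42$ and $(D,t_1,t_2)$ is $(7,6,1)$ or $(7,2,3)$.
\end{prop}

\begin{proof}
We show that the set $B$ of Proposition \ref{twovalued} is invariant under the subgroup of order $b$. By part (i) of that proposition, this subgroup then lies in $G_1$. Part (iii) and Proposition \ref{periods}(iii) give the remaining statements.

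If $\ell$ divides the order of $\chi$, then $\chi(\phi)\neq1$ by \eqref{e23}, so $\tau(N_2,\chi)\neq0$. By Lemma \ref{torY} and \eqref{mult}, $\chi(B)=0$ for $\chi$ of order $k$, and also for $\chi$ of order $14$ when $k=42$. If $k\neq42$, then $B$ is invariant under a subgroup of prime order by Lemma \ref{sums}(i). That order is $b$, because $a$ divides $D$.

Let $k=42$, and suppose that $B+21\neq B$. If $D$ is $7$ or $14$, then Lemma \ref{sums}(ii) gives $u=7$, which is not prime to $D$. So $D$ is $21$ or $42$. Let $\chi$ have order $6$. If $\chi(B)=0$, the same lemma gives $u=21$, which is again impossible. Hence $\tau(N_2,\chi)=0$.

Suppose that $D=21$. If $t_2=1$, then $\chi$ agrees on $N_2$ with a character of order $3$. If $t_1=1$, then a character of order $14$ agrees on $N_1$ with one of order $7$. In either case, \eqref{mult} contradicts Lemma \ref{torY}(ii).

So $D=42$ and $t_1=t_2=1$. By \eqref{torS}, $6$ divides $e$ and $n_1n_2$, but it divides neither $n_1$ nor $n_2$. We may assume that $2\mid n_1$ and $3\mid n_2$. Since $\Delta_1(1)=1$, Lemma \ref{pull} gives rigid representations with images $\Gamma(2,3,3)=A_4$ and $\Gamma(2,3,2)=S_3$. This contradicts Proposition \ref{budget}.
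\end{proof}

In all three cases $D$ divides $a$. If the order of $\chi$ divides $a$ and $\chi(\mu_1)\neq1$, then \eqref{mult} now reads
\begin{equation}\label{key}
\frac{|Q(\chi(\mu_1))|}{[\mu_1]}\;\tau(N_2,\chi)=\frac1{[2b\mu][rb\mu]}.
\end{equation}

\begin{lemma}\label{units}
\quad
\begin{enumerate}
\item[(i)] The numbers $n_1$ and $n_2$ are prime to $D$.
\item[(ii)] Suppose that $t_1=b$ and that $E_1$ contains $m\in\{2,3\}$. Then $Q=\Delta_{m,m'}$ for some $m'$, up to a power of $z$. Both $m$ and $m'$ are units modulo $D$ other than $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be a prime factor of $D$. For $\chi$ of order $q$ we have $\tau(N_2,\chi)=|\Delta_2(\chi(\mu_2))|/[\mu_2]$. Multiply \eqref{key} over all such $\chi$. Each bracket contributes the factor $q$, so the algebraic integers $Q(\chi(\mu_1))$ and $\Delta_2(\chi(\mu_2))$ have norm $\pm1$. If $q$ divided $n_1$, then $\chi(x_2)=1$, and by \eqref{torS} the second norm would be $\pm n_2^{q-1}$. The same holds with the indices exchanged. This proves (i).

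In (ii), all the $S_h$ equal a single set $S$. The polynomial $(1-z^m)\sum_{j\in S}z^j$ is a sum of $m$ monomials, with one exponent in each residue class modulo $m$. It is symmetric, since $Q$ is. As $m\leq3$, it equals $1+z^{m'}+\dots+z^{(m-1)m'}$ up to a power of $z$, for some $m'>0$ prime to $m$. So $Q=\Delta_{m,m'}$ and $E_1=\langle m,m'\rangle$.

The norm argument shows as before that $mm'$ is prime to $D$. We have $m'\geq2$ since $1\notin E_1$. One of the coprime elements $u,D-u$ of $E_1$ is not a multiple of $m$, so $m'\leq D-2$. Finally, $2\leq m\leq D-2$ because $D\geq7$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there is a counterexample. After taking its mirror image if necessary, we are in the situation of Section \ref{prelim}. We retain the notation above. Proposition \ref{structure} leaves three cases.

\medskip\noindent
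Case i: $t_2=1$ and $e>1$. A common prime factor of $e$ and $n_1n_2$ would divide $|H_1(N_2(\lambda_1))|=D$. So $n_1,n_2,e$ are pairwise coprime by Lemma \ref{units}(i), and $(n_1,n_2,d)$ is large for every divisor $d\geq2$ of $e$. By Lemma \ref{pull}, $Q$ vanishes at all nontrivial $e$-th roots of unity. Hence $e$ divides $Q(1)=t_1/b$.

This forces $e=3$ and $(D,t_1,t_2)=(7,6,1)$. The semigroup $\langle n_1,n_2\rangle$ contains $v$ and $7-v$, and $3\nmid n_1n_2$. So $\{n_1,n_2\}=\{2,5\}$ and $v\equiv\pm2\pmod7$. Applying \eqref{lattice} to $\phi$ gives $10\equiv\pm3v\equiv\pm6\pmod7$, which is false.

\medskip\noindent
Case ii: $t_2=1$ and $e=1$. Now $v\equiv\pm n_1n_2\pmod D$. By Proposition \ref{periods}, both $D$ and $|D-n_1n_2|$ lie in $\langle n_1,n_2\rangle$. Since $D$ is prime to $n_1n_2$, \eqref{semi} shows that $D>n_1n_2$. For the same reason, both coefficients in $D-n_1n_2=in_1+jn_2$ are positive. Thus $D\geq n_1n_2+n_1+n_2\geq11$, so $D=a$ and $t_1=b$.

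The table below lists all possibilities. In each row, $mn_1n_2\equiv\pm j\pmod D$ and $j\notin\langle n_1,n_2\rangle$.
\[
\begin{array}{c|c|c|c}
\{n_1,n_2\} & D & m & j\\ \hline
\{2,3\} & 11,\ 13 & 2 & 1\\
\{2,3\} & 17,\ 19 & 3 & 1\\
\{2,5\} & 17 & 2 & 3\\
\{2,5\} & 19,\ 21 & 2 & 1\\
\{3,4\} & 19 & 2 & 5
\end{array}
\]
So $m\in E_1$ by Proposition \ref{periods}(i). By Lemma \ref{units}, \eqref{torS} and \eqref{key},
\[[mm'\mu_1]\,[\phi]\,[2b\mu]\,[rb\mu]=[m\mu_1]\,[m'\mu_1]\,[n_1\mu_2]\,[n_2\mu_2]\]
for every nontrivial character of the quotient $\Z/a$ of $H_1(Y)$. All eight classes generate this quotient. By Lemma \ref{Franz}, $\phi$ agrees there with one of the four classes on the right, up to sign. But $\phi=\pm\mu_1=n_1n_2\mu_2$, so one of $m,m',n_1,n_2$ is $\pm1$ modulo $D$. This contradicts Lemma \ref{units}(ii) or the table.

\medskip\noindent
Case iii: $(D,t_1,t_2)=(7,2,3)$. One of $u,7-u$ is $2$ or $3$, so Lemma \ref{units}(ii) applies. Each singular fiber $x_i$ generates $H_1(N_2,T)=\Z/3$. By Lemma \ref{units}(i), $x_i$ therefore generates the quotient $\Z/21$ of $H_1(Y)$, and $\phi$ generates $\langle\mu_1\rangle$. For a nontrivial character $\chi$ of $\Z/21$, put
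\[R(\chi)=\frac{[x_1][x_2]}{[4\mu][10\mu]}.\]
If $\chi$ has order $3$, then $R(\chi)=1$. If it has order $7$ or $21$, then \eqref{key} gives
\begin{equation}\label{R}
R(\chi)=\frac{[mm'\mu_1][\phi]}{[m\mu_1][m'\mu_1]}.
\end{equation}
The right side depends only on $\chi(\mu_1)$, which is a seventh root of unity. Hence $R(\chi^8)=R(\chi)$ for all nontrivial $\chi$. Multiplication by $8$ exchanges $4\mu$ and $-10\mu$ in $\Z/21$. So Lemma \ref{Franz} gives $x_2=\pm8x_1$ in $\Z/21$.

Let $\chi$ have order $7$, and let $\omega$ have order $3$. For a generator $\xi$ of $\Z/21$, the product $[\xi][8\xi]$ equals $[\xi]^2$ at $\chi$. At $\chi\omega$ it equals $[3\xi]/[\xi]$, where the last two brackets are taken at $\chi$. The equality $R(\chi\omega)=R(\chi)$ thus becomes
\[[3x_1]\,[4\mu]^3=[12\mu]\,[x_1]^3\]
for all $\chi$ of order $7$. By Lemma \ref{Franz}, $x_1=\pm4\mu$ in $\Z/7$, so $R(\chi)=1$ for these characters. One more application of Lemma \ref{Franz}, to \eqref{R}, shows that $m$ or $m'$ is $\pm1$ modulo $7$. This contradicts Lemma \ref{units}(ii).

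\medskip
All three cases are impossible, so no counterexample exists.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main}, a knot with a non-integral finite surgery is not hyperbolic. Every torus knot has non-integral lens space surgeries \cite{Moser}. A satellite knot with a finite surgery is a cable of a torus knot \cite{BZ96}. By the classification in \cite{BH}, the cables with a non-integral finite surgery are those of Table \ref{table} and their mirror images. This proves (i).

For (ii), each slope $p/2$ in the table has $p\geq43$ and yields a finite non-cyclic group. A torus knot has such a surgery of slope $p/2>0$ only if $p\leq23$ \cite{Moser}. The values of $p$ in the table are distinct, and the finite surgeries on the mirror images have negative slopes. So the slope determines the knot.
\end{proof}

\end{document}
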